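\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\gr}{\mathfrak{g}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\lc}{\mathsf{l}}
\newcommand{\rc}{\mathsf{r}}
\newcommand{\xc}{\mathsf{x}}

\begin{document}

\title[Undecidability of Destabilization]{Legendrian Contact Homology and the Undecidability of Destabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n\ge 2$, no algorithm can decide whether a Legendrian $n$-sphere in standard contact $\R^{2n+1}$ is stabilized, whether its contact homology vanishes, or whether two such spheres are Legendrian isotopic.
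\end{abstract}

\maketitle

\section{Introduction}

Classifications of Legendrian knots, such as those of Etnyre and Honda \cite{EH}, are organized around the representatives that cannot be destabilized, and so they depend on recognizing these representatives. Shonkwiler and Vela-Vick \cite{SV} investigated how far Legendrian contact homology \cite{Ch,El} can serve this purpose. They proved that it can be nonzero below the maximal Thurston--Bennequin number, by letting Ng's characteristic algebra \cite{Ng} act on an infinite-dimensional vector space. The test is incomplete, as they conjectured and Sivek \cite{Si} proved. A complete test nevertheless exists: work of Dynnikov and Prasolov gives algorithms which decide whether a Legendrian knot in $\R^3$ destabilizes \cite{DP1} and whether two Legendrian knots are isotopic \cite{DP2}.

More is at stake in higher dimensions. For $n\ge2$, a connected Legendrian in $\R^{2n+1}$ is a stabilization exactly when it is \emph{loose}, and Murphy \cite{Mu} showed that loose Legendrians are classified by their formal data. Recognizing stabilizations therefore means locating the border between flexibility and rigidity. Contact homology \cite{EES} vanishes for loose Legendrians, but Ekholm \cite{Ek} showed that the converse is again false. One may still hope for some other test, as in dimension three. We show that there is none.

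The \emph{trace} of a Legendrian sphere in $\R^{2n+1}\subset\partial B^{2n+2}$ is the Weinstein domain obtained by attaching a handle to the ball along it. Coefficients are in $\kk=\Z/2$ throughout.

\begin{theorem}\label{thm:main}
Fix $n\ge2$. For Legendrian $n$-spheres in standard contact $\R^{2n+1}$, each of the following questions is algorithmically undecidable.
\begin{enumerate}
\item Is a given sphere loose?
\item Does its contact homology, or its characteristic algebra, vanish?
\item Are two given spheres Legendrian isotopic?
\item Is the trace of a given sphere Weinstein homotopic to a flexible domain?
\end{enumerate}
\end{theorem}

\begin{remark}
By the results of Dynnikov and Prasolov, the bound on $n$ is sharp: destabilization and Legendrian isotopy in $\R^{2n+1}$ are decidable if and only if $n=1$. Smooth knotting plays no part, since all $n$-spheres in $\R^{2n+1}$ are smoothly isotopic when $n\ge2$.
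\end{remark}

Let $G$ be the product of two free groups of rank two. Mihailova \cite{Mi} found a finitely generated subgroup $M\subset G$ for which membership is undecidable. To each word $w$ in the generators of $G$ we assign, by an algorithm, a Legendrian sphere $\Lambda_w\subset\R^{2n+1}$. Theorem~\ref{thm:main} is a consequence of the next two statements, which are proved in Sections~\ref{sec:nonvanishing} and~\ref{sec:loose}.

\begin{theorem}\label{thm:nonvanishing}
If $w\notin M$, then the contact homology and the characteristic algebra of $\Lambda_w$ are nonzero, and so is the wrapped Fukaya category of its trace.
\end{theorem}

\begin{proposition}\label{pro:loose}
If $w\in M$, then $\Lambda_w$ is loose.
\end{proposition}

\begin{remark}
The words outside $M$ are not recursively enumerable. Hence any obstruction to looseness which can be confirmed by a finite computation whenever it is present must miss some nonloose $\Lambda_w$. As in \cite{SV}, our certificate of nonvanishing has infinite rank.
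\end{remark}

The closest earlier results are the undecidability theorems of Seidel \cite{Se} and McLean \cite{Mc} for contact and Stein structures in high dimensions. These start from Lagrangian submanifolds with arbitrary fundamental group. That method is unavailable for $n=2$, where the Lagrangians are $3$-manifolds and their groups have solvable word problem. We instead let $M$ act on the curves in a surface, embedding it in a mapping class group as Makanina \cite{Ma} did for braid groups.

In outline, we find two local Legendrian configurations $A$ and $B$ and a surface bundle with monodromy group $M$. The configuration $A$ excludes a certain curve $c_0$ in the fiber, while $B$ requires the curve $w(c_0)$. If $w\in M$, then $B$ can be carried around the base until the two conditions conflict, and a zigzag appears. If $w\notin M$, then the entire $M$-orbit of $w(c_0)$ assembles into a microsheaf satisfying both. The passage from this bundle to $\R^{2n+1}$ uses flexible cobordisms, following Eliashberg--Ganatra--Lazarev \cite{EGL} and Lazarev \cite{La}.

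Our construction does not address recognition of the standard Legendrian unknot, but we expect the same answer.

\begin{conjecture}
No algorithm recognizes the standard Legendrian unknot in $\R^5$.
\end{conjecture}

We use \cite{CE} as a reference for Weinstein manifolds and $h$-principles, and \cite{KS} for sheaves. The form in which a Legendrian is given to an algorithm is discussed in Appendix~\ref{app:computable}.

\section{The Spheres $\Lambda_w$}\label{sec:spheres}

\subsection{The local models}\label{ssec:local}
Give $J^1(\R^n)$ coordinates $(q,p,t)$ and the contact form $dt-p\,dq$, and write $q=(q_1,q')$. Let $P$ be the union of four Legendrian planes with horizontal fronts at heights
\[
b<\ell<a<r.
\]
We use the same letter for a sheet of a front and for its height function.

In the one-dimensional version of this front, replace the line $\ell$ by an arc with three sheets $\ell_1,m,\ell_2$. It begins as $\ell_1=\ell$, and from left to right:
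\begin{itemize}
\item a left cusp between $a$ and $r$ creates sheets $m>\ell_2$;
\item $\ell_2$ crosses $a$ and then $\ell_1$;
\item $m$ crosses $a$;
\item a right cusp joins $m$ to $\ell_1$, and the arc continues as $\ell_2=\ell$.
\end{itemize}
The last two crossings commute, after which Legendrian Reidemeister moves of types II and I restore the straight line. So the new front is the image of the old one under a compactly supported contact isotopy of $J^1(\R)$. Extend this isotopy to $J^1(\R^n)$ by fixing $q'$ and multiplying $p'$ by the conformal factor. Call its time-one map $\Phi$, and put $\widetilde P=\Phi(P)$.

We arrange that, over a slab $I\times\R^{n-1}$ lying just before the crossing of $m$ with $a$, the front of $\widetilde P$ consists of six horizontal sheets
\begin{equation}\label{eqn:order}
b<\ell_2<\ell_1<a<m<r.
\end{equation}
Call $\{b,\ell_2\}$ the \emph{lower pair} and $\{\ell_1,a\}$ the \emph{upper pair}. Choose two small round balls in the slab which are far apart in the $q'$ direction. This is possible because $n\ge2$.

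Over the first ball, subtract a radial bump function from both sheets of the upper pair. Choose the function to have maximum greater than $a-b$, and no critical values other than $0$ and this maximum. The upper pair then passes transversely through the lower pair, and we obtain an embedded Legendrian $\widetilde A$. This is a variant of the stabilization in \cite{Mu}.

Over the second ball, place a sphere of revolution $\widetilde B$ with four sheets $\beta_1\le\beta_2\le\beta_3\le\beta_4$, all below $m$. Over the center only $\beta_1$ and $\beta_4$ are present, and everywhere $\beta_1<b$ and $\beta_4>a$. Moving outward along a radius:
\begin{itemize}
\item a cusp between the two pairs creates $\beta_2$ and $\beta_3$;
\item $\beta_3$ rises through the upper pair, and $\beta_2$ descends through the lower pair;
\item cusps join $\beta_1$ to $\beta_2$ and $\beta_3$ to $\beta_4$.
\end{itemize}

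Set $A=\Phi^{-1}(\widetilde A)$ and $B=\Phi^{-1}(\widetilde B)$. We label the four components of $A$ by $b,\ell,a,r$. There are disjoint round balls $D_A,D_B\subset\R^n$ such that $A$ differs from $P$ only in a compact set over the interior of $D_A$, and $B$ lies over the interior of $D_B$. Lemma~\ref{lem:zigzag} will produce a loose chart for $B$ disjoint from $A$. Fix a large ball $D\supset D_A\cup D_B$ over which this chart lies. Rescale $(p,t)$ so that the chart and all of the above constructions lie in $|t|<1$.

\subsection{The surface}\label{ssec:surface}
Let $F$ be the plumbing of a chain of six annuli with cores $c_0,\dots,c_5$. It has genus three and connected boundary. The graph $\ff=c_0\cup\dots\cup c_5$ has five $4$-valent vertices and ten edges. The curve $c_0$ consists of the vertex $Q=c_0\cap c_1$ and a single edge $e_0$.

Build $F$ from Weinstein handles, so that it carries a Liouville form $\lambda_F$ with core $\ff$. Near each vertex we take $\lambda_F=\frac12(\xi\,dx-x\,d\xi)$, with the half-edges straight rays. At $Q$ we use such coordinates on a disk of radius $3$, and let the half-edges be the rays through
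\[
(x,\xi)=(1,2b),\quad(1,2\ell),\quad(1,2a),\quad(1,2r).
\]
Name them $b,\ell,a,r$, choosing the labels so that $a$ and $b$ are the two ends of $e_0$. Around the cocore of each edge there is a strip $|s|\le1$ on which $\lambda_F=2\sigma\,ds+s\,d\sigma$ and the edge is $\sigma=0$.

A nontrivial free homotopy class of unoriented loops in $F$ has a unique representative in $\ff$ without backtracking. Call the class \emph{admissible} if this representative never passes through $Q$ along the pair of half-edges $\{a,b\}$. Thus $c_0$ is not admissible. The class of $\partial F$ is admissible, because it only turns between cyclically adjacent half-edges. Let $\tau_j$ be the Dehn twist about $c_j$.

\begin{lemma}\label{lem:group}
There is a homomorphism from $G$ to the subgroup $\langle\tau_1,\dots,\tau_5\rangle$ of the mapping class group of $F$ such that $g(c_0)$ is admissible for every $g\ne1$.
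\end{lemma}

\begin{proof}
Choose conventions so that $\langle c_j,c_{j+1}\rangle=1$ and $\tau_j(y)=y+\langle y,c_j\rangle c_j$ on $H_1(F)$. The lattices $H=\Z c_1\oplus\Z c_2$ and $H'=\Z c_4\oplus\Z c_5$ are unimodular and orthogonal. The twists $\tau_1,\tau_2$ generate $SL_2(\Z)$ on $H$ and act trivially on its orthogonal complement. The same holds for $\tau_4,\tau_5$ and $H'$.

Choose a free subgroup of rank two in $SL_2(\Z)$ whose nontrivial elements are all hyperbolic. Lift its generators to the commuting groups $\langle\tau_1,\tau_2\rangle$ and $\langle\tau_4,\tau_5\rangle$. This gives an action of $G$ in which every homology class with nonzero components in both $H$ and $H'$ has trivial stabilizer. For $\gamma=\tau_3\tau_2\tau_1^2$, the class
\[
\gamma(c_0)=c_0+2c_1+2c_2+2c_3
\]
is of this kind, since it pairs to $-1$ with $c_1$ and to $2$ with $c_4$. After conjugating the action by $\gamma$, the homology class of $c_0$ has trivial stabilizer.

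Every $g\in G$ is supported near $c_1\cup\dots\cup c_5$. Hence $g(c_0)$ is represented by $e_0$ followed by a reduced loop in this subgraph based at $Q$. If $g\ne1$, that loop is nonempty, and so $g(c_0)$ is admissible.
\end{proof}

From now on, we write each generator of $G$, and each member of a generating set $m_1,\dots,m_k$ of $M$, as a fixed word in $\tau_1^{\pm1},\dots,\tau_5^{\pm1}$.

A \emph{marking} of $F$ is a pair $(\gr,\lambda)$, where $\gr$ is a graph onto which $F$ deformation retracts, and $\lambda$ is a primitive of $d\lambda_F$ which vanishes on the edges of $\gr$ and equals $\lambda_F$ near $\partial F$. We use two kinds of paths of markings.

In a \emph{turn}, the graph moves by an isotopy of its edges. The vertices stay fixed, and near them the half-edges remain straight rays in the coordinates above. Any such motion lifts to a path of markings. Indeed, since $\partial F$ is connected, the periods of $\lambda$ along the graph can be corrected by closed forms supported away from $\partial F$. One then subtracts the differential of a function extending the primitive of $\lambda$ along the graph. A smooth extension exists at the vertices because the radial form vanishes on every ray.

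For a \emph{slide}, suppose that $c_j$ has a neighborhood $|\sigma|<\epsilon$ in which $\lambda=\sigma\,d\theta$ and the other edges are vertical. Let $\kappa(\sigma)$ equal $1$ near $0$ and $0$ near $\epsilon$. For $\nu\in[0,1]$, define $T_\nu$ by
\[
(\theta,\sigma)\mapsto(\theta\pm2\pi\nu\kappa(\sigma),\sigma)\qquad\text{for }0<\sigma<\epsilon,
\]
and by the identity elsewhere. Although $T_\nu$ is discontinuous along $c_j$, the form $(T_\nu)_*\lambda$ is smooth and equals $\sigma\,d\theta$ near $c_j$. Together with the graph $c_j\cup T_\nu(\gr\setminus c_j)$ it defines a marking. The map $T_1$ is the Dehn twist $\tau_j^{\pm1}$.

A turn brings $(\ff,\lambda_F)$ into position for a slide. First make $c_j$ smooth and transverse to the other edges, and choose cotangent coordinates in which those edges are vertical. Near $c_j$ we then have $\lambda-\sigma\,d\theta=dh$ with $h$ vanishing on the graph, and we gradually subtract the differential of a cutoff of $h$. Following this turn by a slide and by the image of the reversed turn, we connect $(\ff,\lambda_F)$ to its image under $\tau_j^{\pm1}$. Concatenation does the same for any word in the twists.

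\subsection{The Liouville domains}\label{ssec:domains}
Let $N$ be the connected sum of $k$ copies of $S^1\times S^{n-1}$, with its standard disjoint nonseparating spheres $\Sigma_1,\dots,\Sigma_k$. Embed $D$ in their complement. Let $\Sigma_0\subset D$ bound a ball which is slightly larger than $D_B$ and misses $D_A$. Cut $N\times F$ along these spheres and reglue by $m_1,\dots,m_k$ and $w$. The result is a bundle $E_w\to N$ whose monodromy group, based in $D_A$, is $M$. Transport from $D_B$ to $D_A$ within $D$ is given by $w$.

Using the paths just constructed over collars of the spheres, we give the fibers a smooth family of markings $(\gr_q,\lambda_q)$, equal to $(\ff,\lambda_F)$ outside the collars. Define
\[
X_w=\{\eta\in T^*E_w:\ \eta\text{ restricts to }\lambda_q\text{ on the fiber through its base point}\},
\]
with the restriction of the tautological $1$-form. In a local trivialization this is $F\times T^*U$ with the form $\lambda_q+p\,dq$. Its differential is symplectic, and its Liouville field is
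\[
Z_q+\bigl(p+(\partial_q\lambda_q)(Z_q)\bigr)\partial_p,
\]
where $Z_q$ is the Liouville field of $\lambda_q$. Choose a metric on $N$ and a connection on $E_w$, both standard over $D_A\cup D_B$, with the connection trivial near $\partial F$. For large $R$, the set $\{|p|\le R\}$ is then a Liouville domain. Here and below we round corners.

This construction makes sense for any fiberwise Liouville form equal to $\lambda_F$ near $\partial F$. \emph{Since the fibers are surfaces, such forms make up a convex set.} Up to Liouville homotopy, the domain therefore depends only on the smooth bundle.

The graphs $\gr_q$ lift to a singular Lagrangian $\cc_1\subset X_w$ on which the Liouville form vanishes. Explicitly, an edge parametrized by $\gamma_q$ is lifted by $p=-\lambda_q(\partial_q\gamma_q)$. The lifts agree at the vertices, where $\lambda_q=0$.

We now remove the critical handles. Center the coordinate $q$ on $D_A$. Let $u$ be a small vector field supported in $D_A$, equal to $-\delta q$ on a concentric ball over which lies the whole region where $A\ne P$. Let $\chi(s)$ be a cutoff function on each of the ten strips, equal to $1$ near $s=0$. Subtract $d(\chi(s)\,p(u))$ from the Liouville form. This changes nothing near the vertices, and over the strips the Liouville flow becomes
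\begin{equation}\label{eqn:flow}
\dot s=-s,\qquad \dot q=\chi u,\qquad \dot\sigma=2\sigma-\chi'\,p(u),\qquad \dot p=p-\chi\,(Du)^{T}p.
\end{equation}
For small $\epsilon$, it points into the ten tubes $\{s^2+|q|^2<\epsilon^2\}$. Deleting these tubes from $\{|p|\le R\}$ leaves a Liouville domain $V_w$. Its boundary meets $\cc_1$ in ten Legendrian spheres, one for each edge.

Over $D_A$ and $D_B$, consider the hypersurface $\{x=1,\ |\xi|<2\}$ near $Q$. With $t=\xi/2$, the Liouville form restricts to $-(dt-p\,dq)$. We thus identify this hypersurface with the part $|t|<1$ of the $1$-jet space, and it meets $\cc_1$ in $P$. We take $R$ large enough to accommodate all the compact sets of Section~\ref{ssec:local}.

A Liouville trajectory crosses this hypersurface at most once. Trajectories through points outside $P$ reach $\partial V_w$: either $p\ne0$ and $|p|$ grows exponentially, or $p=0$ and the $F$-coordinate is outside the core. By \eqref{eqn:flow}, so do the trajectories through $P$ over the region where $A\ne P$.

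Form $\cc_0\subset V_w$ from $\cc_1\cap V_w$ by replacing the trajectories through $P$ over that region with the trajectories through $A$, and adding the trajectories through $B$. The Liouville form vanishes on $\cc_0$, and
\[
K_w=\cc_0\cap\partial V_w
\]
is a Legendrian link of eleven spheres lying over $D$. Write $V$ and $K$ for the domain and link associated with the empty word, using the constant marking over all of $D$. By convexity there is a Liouville homotopy from $V_w$ to $V$ supported over $D$. We use it, with Gray's theorem, to regard $K_w$ as a link in $\partial V$.

\begin{lemma}\label{lem:subcritical}
The domain $V$ is Liouville homotopic to a subcritical Weinstein domain. Its tangent bundle has a complex trivialization for which the stable Gauss map to $U/O$ of every component of every $K_w$ is nullhomotopic.
\end{lemma}

\begin{proof}
Choose a Morse function $h$ on $N$ with critical points outside the collars and with a single local maximum, at the center of $D_A$. Choose a small gradient-like field $v$ for $h$, standard near the critical points and equal to $u$ near the maximum. Deform $\chi\,p(u)$ linearly to $\eta(\tilde v)$, where $\tilde v$ is the horizontal lift of $v$. Nothing changes near the tubes, so this is a Liouville homotopy.

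The final Liouville field covers $v$. Near the fibers over the critical points of $h$, it is a product of Weinstein structures. Adding a large multiple of $h$ to an extension of the product Lyapunov functions shows that it is gradient-like. Its zeros are pairs of critical points in $F$ and $N$, and their indices add. The zeros of index $n+1$ are exactly those in the deleted tubes.

Since $c_0,\dots,c_5$ form a basis of $H_1(F)$, the surface has a framing in which they all have winding number zero. The twists preserve it up to homotopy, and $E_w$ is pulled back from a wedge of circles, so its vertical tangent bundle is trivial. As $N$ is stably parallelizable, $TX_w$ is stably trivial, and hence trivial for dimension reasons. Fix a trivialization for the empty word and transport it by the homotopies above.

Each of the ten spheres in $\cc_1\cap\partial V_w$ bounds a Lagrangian disk in $X_w$, so its Gauss map is nullhomotopic. Scaling the bump function shows that passing from $P$ to $A$ is a Legendrian regular homotopy. Finally, the only singularities of the front projection of $\widetilde B$ are cusp edges with trivial normal bundle. Its stable Gauss map therefore factors up to homotopy through the circle $U(1)/O(1)$, and is nullhomotopic because $n\ge2$.
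\end{proof}

\subsection{The spheres}\label{ssec:spheres}
The domain $V$ is a thickening of an $n$-complex. By Smale--Hirsch theory and general position, it embeds smoothly in $B^{2n+2}$ compatibly with the trivialization of Lemma~\ref{lem:subcritical}. The complement $C$ is $n$-connected relative to $\partial B^{2n+2}$. Since $2n+2\ge6$, it can be built on $\partial V$ from handles of index at most $n+1$. By \cite[Theorem 13.1]{CE}, $C$ carries a flexible Weinstein structure extending that of $V$, in the formal class given by the embedding. By uniqueness of flexible structures \cite[Chapter 14]{CE}, $V\cup C$ is Weinstein homotopic to the standard ball.

Using Murphy's $h$-principle, we arrange that the attaching spheres of the critical handles of $C$ have loose charts in the part of $\partial V$ over $N\setminus D$. All of these choices are independent of $w$.

After a small Legendrian perturbation, $K_w$ misses the attaching spheres of $C$, and the critical attaching link is loose in the complement of $K_w$. The Liouville flow now carries $K_w$ to a link in the standard $S^{2n+1}$, which we may suppose lies in $\R^{2n+1}$. Join its eleven components by Legendrian connected sums along ten disjoint isotropic arcs \cite{DR1}. The resulting sphere is $\Lambda_w$. Our arguments apply to any choice of perturbation and arcs.

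\section{The Proof of Theorem~\ref{thm:nonvanishing}}\label{sec:nonvanishing}

We first reduce the theorem to the construction of a microsheaf. Let $\cc$ be a subset of a stably polarized exact symplectic manifold $W$. By a \emph{microsheaf on $\cc$} we mean a microsheaf of complexes of $\kk$-vector spaces, in the sense of Nadler and Shende \cite{NS}, supported on $\cc\times\{0\}$ in the contactization $W\times\R$. No finiteness or boundedness is assumed. We use two results.

\begin{itemize}
\item (Quantization; see \cite[Theorem 1.3 and the discussion preceding it]{NS} and \cite[Lemmas 3.2.2 and 3.2.8]{LNS}.) Let $W$ be a stably polarized Weinstein manifold with Whitney stratified core. Let $Y\subset W\times\R$ be a compact Whitney stratified isotropic subset which projects injectively to $W$. Then microsheaves supported on $Y$ embed fully faithfully in microsheaves on the core.
\item (Comparison; \cite[Theorem 1.4]{GPS}.) After a deformation making $W$ analytic with subanalytic core, the compact objects in the compactly generated category of microsheaves on the core form the opposite of the perfect wrapped Fukaya category of $W$.
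\end{itemize}

\begin{proposition}\label{pro:criterion}
Let $\Lambda\subset\R^{2n+1}$ be a Legendrian sphere with stably polarizable trace. Suppose that a domain Liouville homotopic to the trace contains a compact Whitney stratified set $\cc$, on whose strata the Liouville form vanishes, and that $\cc$ carries a nonzero microsheaf. Then the wrapped Fukaya category of the trace, the contact homology of $\Lambda$, and the characteristic algebra of $\Lambda$ are all nonzero.
\end{proposition}

\begin{proof}
The Liouville homotopy gives an exact symplectomorphism of completions. It lifts to the contactizations and carries $\cc\times\{0\}$ to a set $Y$ as above. By quantization and comparison, the wrapped Fukaya category is nonzero. This category is generated by the cocore of the single critical handle \cite{CDGG}, whose wrapped Floer homology is the contact homology of $\Lambda$ \cite{BEE,EL}. Finally, the characteristic algebra is nonzero whenever the contact homology is \cite{DR2}.
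\end{proof}

Microsheaves can be glued over open covers, and we will produce them locally from ordinary sheaves in two ways. A sheaf on $\R^{n+1}\times\R$ gives a microsheaf on $J^1(\R^{n+1})$, and a sheaf on a manifold gives a microsheaf on its microsupport in the cotangent bundle. Over $\kk=\Z/2$, the space of invertible complexes is the discrete group $\Z$ of shifts. So the identification with either model is unique up to shift, whatever the polarization. In particular, the direct sum of all shifts of a model sheaf determines a microsheaf without ambiguity.

Call a microsheaf \emph{simple} if its microstalks at the smooth points of its support are shifts of $\kk$. Call a subset of the contactization a \emph{branch} if, locally in suitable contact coordinates, it is the $1$-jet graph of a $C^1$ function.

\begin{lemma}\label{lem:branch}
Simple microsheaves with support a given branch $S$ exist locally, are locally unique up to shift, and have contractible spaces of automorphisms. Consequently, the direct sums of all their shifts glue canonically to a microsheaf $\OO_S$ on $S$.
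\end{lemma}

\begin{proof}
Microsupport is invariant under $C^1$ diffeomorphisms \cite[Proposition 5.1.1]{KS}, so we may straighten the graph to a hyperplane. Microsheaves on its conormal are local systems of complexes, and $\kk[i]$ has a contractible space of automorphisms.
\end{proof}

Smooth Lagrangian pieces of $\cc_0$ are branches. Wherever the marking is constant or undergoes a turn, the union of any two half-edges at a vertex also sweeps out a branch of $\cc_1$. To see this, write $\lambda_q=\frac12(\xi\,dx-x\,d\xi)+dh_q$, with $h_q$ vanishing on the half-edges, and absorb $h_q$ into $p$ and the contactization coordinate. Choose linear symplectic coordinates in which one half-edge has $x>0$ and the other has $x<0$. Adding $x\xi/2$ to the contactization coordinate turns the contact form into
\begin{equation}\label{eqn:jet}
dz-\xi\,dx-p\,dq.
\end{equation}
The two half-edges become the $1$-jet graph of a $C^1$ function of the form $z=f_\pm(q)x^2$ for $\pm x\ge0$.

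Near $A$ and $B$ we need the following sheaves. They are written out in Appendix~\ref{app:complexes}.

\begin{lemma}\label{lem:local}
For each two-element subset $\{i,j\}\ne\{a,b\}$ of $\{b,\ell,a,r\}$, there is a simple sheaf on $\R^n\times\R$ whose microsupport at infinity is the union of the components $i$ and $j$ of $A$. There is also a simple sheaf whose microsupport at infinity is the union of $B$ with the components $a$ and $b$ of $P$. All of these sheaves vanish for $|t|\ge1$.
\end{lemma}

We can now carry out the main construction.

\begin{lemma}\label{lem:microsheaf}
Suppose that $w\notin M$. For any stable polarization of $V_w$, there is a microsheaf on $\cc_0$ whose restriction to a collar $S$ of $K_w$ in $\cc_0$ is a countably infinite direct sum of copies of $\OO_S$.
\end{lemma}

\begin{proof}
In the fiber over $D_A$, consider the countable set of free homotopy classes
\[
\mathcal Y=\{gw(c_0):g\in M\}\cup\{\partial F\}.
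\]
Since $gw\ne1$ for $g\in M$, every member of $\mathcal Y$ is admissible by Lemma~\ref{lem:group}. The set $\mathcal Y$ is invariant under the monodromy, so it determines a set of classes in every fiber of $E_w$. In the trivialization over $D_B$, this set contains $c_0$.

Away from the slides and from $D_A\cup D_B$, the reduced representative of a class $y$ locally sweeps out finitely many branches of $\cc_0$, counted with multiplicity. Let $\OO_y$ be the microsheaf which is locally the direct sum of the corresponding objects from Lemma~\ref{lem:branch}. We claim that $\OO_y$ extends across each of the remaining regions.

In each case we cut $y$ into arcs at the midpoints of certain edges. For each arc we give a microsheaf which is simple along the two terminal half-edges, and which over the border of the region is a simple microsheaf along the arc. After summing over all shifts, Lemma~\ref{lem:branch} glues these objects canonically at the cuts and identifies the result with $\OO_y$ over the border.

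\emph{A slide along $c_j$.} Cut at all edges outside $c_j$. There is at least one cut, since $y$ traverses $e_0$ and $j\ge1$. Arcs which miss $c_j$ sweep out branches as before.

Over the collar $U$ of the slide, a neighborhood of $c_j$ in the fibers gives a neighborhood of the zero section in $T^*(U\times c_j)$. There $\cc_0$ is the zero section together with conormal rays to the graphs of the positions of the other half-edges. Lift an arc of $y$ to the universal cover $\R$ of $c_j$, and suppose that it enters at $\theta_1(q)$ and leaves at $\theta_2(q)$. Let $H_i=\{\theta\ge\theta_i(q)\}$ if the corresponding half-edge lies in $\sigma>0$, and let $H_i=\{\theta\le\theta_i(q)\}$ otherwise.

If the two half-edges lie on the same side, then $\theta_1-\theta_2$ is a nonzero constant, and we take the cone of the restriction map between $\kk_{H_1}$ and $\kk_{H_2}$. If they lie on opposite sides, we take the cone of
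\[
\kk_{U\times\R}\longrightarrow\kk_{H_1}\oplus\kk_{H_2}.
\]
In both cases the cone is simple, and its microsupport consists of the two conormal rays and the zero section between $\theta_1$ and $\theta_2$. This remains true when $\theta_1$ and $\theta_2$ pass each other. Its pushforward to $U\times c_j$ is the required object. At the far end of the slide, these arcs make up the reduced representative of the transported class.

\emph{The disk $D_A$.} Cut at all edges. Only arcs through $Q$ need attention. Such an arc uses a pair $\{i,j\}$ of half-edges, and $\{i,j\}\ne\{a,b\}$ because $y$ is admissible. Let $\mathcal F$ be the corresponding sheaf from Lemma~\ref{lem:local}. In the coordinates \eqref{eqn:jet}, the Liouville trajectory through $(q,p,t)\in A$ is
\begin{equation}\label{eqn:cone}
x\longmapsto(x,\ \xi=2xt,\ q,\ x^2p,\ z=x^2t),\qquad x>0.
\end{equation}
Pull $\mathcal F$ back to $(x,q,t)$-space and push it forward by the $C^1$ map
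\[
(x,q,t)\longmapsto\bigl(x,\,q,\,\max(x,0)^2\,t\bigr),
\]
which is proper on its support.

For $x>0$ this map is a diffeomorphism, and the result is simple along the trajectories \eqref{eqn:cone}. For $x<0$ the result is zero, because a compactly supported sheaf on a line with microsupport in only one codirection has no cohomology. At $x=0$, every nonzero covector in the microsupport of the pulled-back sheaf has a nonzero $dt$ component. The estimate for proper pushforward \cite[Proposition 5.4.4]{KS} therefore allows only covectors with $z=\xi=p=0$. These lie over the vertex, and so belong to $\cc_0$. Extending along the smooth part of $\cc_0$ gives the required object.

\emph{The disk $D_B$.} Arcs other than those using $\{a,b\}$ sweep out branches. For an arc using $\{a,b\}$, apply the preceding construction to the last sheaf of Lemma~\ref{lem:local}. The resulting object is also simple along the trajectories through $B$.

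This proves the claim. The direct sum over $\mathcal Y$ is a microsheaf on all of $\cc_0$, since crossing a collar only permutes its summands. Near each component of $K_w$, it is a direct sum of at most countably many copies of the canonical object. There is at least one copy on each component, because $\partial F$ traverses every edge and $c_0$ contributes a copy on $B$. A countably infinite direct sum of copies of this microsheaf has the stated form.
\end{proof}

It remains to close up $\cc_0$. Up to Liouville homotopy, the trace of $\Lambda_w$ consists of $V_w$, the cobordism $C$, a piece of the symplectization of $S^{2n+1}$, and one handle. The connected sums give an exact Lagrangian cobordism from the image of $K_w$ to $\Lambda_w$ \cite{DR1}. Let $L$ be the union of the Liouville cylinder over $K_w$ in $C$, this cobordism, and the core of the handle. It is a smooth Lagrangian, diffeomorphic to $S^{n+1}$ with eleven balls removed. Put $\cc=\cc_0\cup L$.

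The Liouville form has a primitive on $L$ vanishing near $\partial L$. After subtracting the differential of an extension, the form vanishes on $\cc$. The Gauss map of $\Lambda_w$ represents the sum of the classes in $\pi_n(U/O)$ of the components of $K_w$. This is zero by Lemma~\ref{lem:subcritical}, so the trace is stably polarizable.

We also need $\cc$ to be Whitney stratifiable. Away from the vertex $Q$ over $D_A\cup D_B$, the strata given by edges, vertices and their intersections are open subsets of smooth submanifolds containing their closures, and the Whitney conditions hold. At the remaining points, make a small Legendrian isotopy of $A$ and $B$, by analytic approximation followed by a cutoff where $A$ is flat, so that they are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. The sheaves of Lemma~\ref{lem:local} follow this isotopy by \cite{GKS}. The cones \eqref{eqn:cone} are then definable, and hence Whitney stratifiable \cite{vdDM}.

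The microsheaf of Lemma~\ref{lem:microsheaf} extends over $L$ as a countably infinite direct sum of copies of $\OO_L$. Proposition~\ref{pro:criterion} now gives Theorem~\ref{thm:nonvanishing}.\qed

\section{The Loose Spheres}\label{sec:loose}

In this section we prove Proposition~\ref{pro:loose} by finding a zigzag in the local model and following it into $\R^{2n+1}$.

\begin{lemma}\label{lem:zigzag}
The sphere $B$ is loose in $J^1(\R^n)\setminus A$.
\end{lemma}

\begin{proof}
We may work with $\widetilde A$ and $\widetilde B$. Consider the part of the segment between the centers of the two small balls which starts just inside the inner cusp edge of $\widetilde B$ and ends once the upper pair has passed below the lower pair. Near this segment, both constructions depend only on a radial coordinate. After a change of base coordinates, the front there is the product of a one-dimensional front with a disk $D^{n-1}$.

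Ignore $m$ and $r$, which lie above everything else, and treat each of the two pairs as a single strand. Reidemeister moves remain valid when a strand is replaced by two parallel ones. Number the strands from the top. Write $\lc_i$, $\rc_i$ and $\xc_i$ for a left cusp, a right cusp and a crossing in positions $i,i+1$. At the left end the strands are $\beta_4$, the upper pair, the lower pair and $\beta_1$, and the front is
\begin{align*}
\lc_3\,\xc_2\,\xc_4\,\rc_5\,\rc_1\,\xc_1
&\simeq \lc_3\,\xc_2\,\xc_4\,\xc_3\,\rc_5\,\rc_1 &&\text{(planar isotopy)}\\
&\simeq \lc_3\,\xc_2\,\xc_4\,\xc_3\,\xc_4\,\xc_5\,\rc_4\,\rc_1 &&\text{(type II: }\rc_5\simeq\xc_4\xc_5\rc_4)\\
&\simeq \lc_3\,\xc_2\,\xc_3\,\xc_4\,\xc_3\,\xc_5\,\rc_4\,\rc_1 &&\text{(type III)}\\
&\simeq \lc_2\,\xc_4\,\xc_3\,\xc_5\,\rc_4\,\rc_1 &&\text{(type II: }\lc_3\xc_2\xc_3\simeq\lc_2)\\
&\simeq \lc_2\,\rc_1\,\xc_2\,\xc_1\,\xc_3\,\rc_2 &&\text{(planar isotopy).}
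\end{align*}
The subword $\lc_2\rc_1$ is a zigzag on $\widetilde B$, contained in a Darboux ball $O\subset\R^3$ which misses the other strands.

Perform this isotopy over a smaller disk $D'\subset D^{n-1}$, cutting off its time parameter toward $\partial D^{n-1}$. Every slice stays embedded, so this is a compactly supported Legendrian isotopy of $\widetilde A\cup\widetilde B$. Afterwards the link meets $O\times T^*D'$ exactly in the product of the zigzag with the zero section. As the cotangent directions are unbounded, this region contains a loose chart \cite{Mu}. Pull it back by an ambient contact isotopy.
\end{proof}

\begin{lemma}\label{lem:transport}
If $w\in M$, then one component of $K_w\subset\partial V_w$ is loose in the complement of the others.
\end{lemma}

\begin{proof}
For the empty word, the hypersurface $\{x=1\}$ of Section~\ref{ssec:domains} is defined over all of $D$. The Liouville flow carries the chart of Lemma~\ref{lem:zigzag} into $\partial V$, where it meets only the component of $K$ coming from $B$. It therefore suffices to show that $(\partial V_w,K_w)$ is contactomorphic to $(\partial V,K)$.

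The components of the group of diffeomorphisms of $F$ relative to its boundary are contractible \cite{ES}. So an $F$-bundle over $N$, trivialized over $D_A$ and $D_B$, is classified by its monodromy based in $D_A$ together with the transport from $D_B$ to $D_A$ within $D$. Dragging $D_B$ around a loop that avoids $D_A$ gives a diffeomorphism of $N$, which we may take to be the identity on both disks. Pulling back by it preserves the monodromy and changes the transport from $w$ to $gw$. Every $g\in M$ arises in this way, and we choose $g=w^{-1}$.

We obtain an isomorphism from $E_w$ to the bundle of the empty word which is the identity over $D_A\cup D_B$. The two fiberwise Liouville forms agree over these disks. Their linear interpolation, together with an interpolation of metrics and connections, gives a Liouville homotopy from $V_w$ to $V$ which is constant over the disks. The corresponding Gray isotopy is stationary there, so it carries $K_w$ to $K$.
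\end{proof}

The loose chart may meet the attaching spheres of $C$. The following consequence of the $h$-principles removes this difficulty.

\begin{lemma}\label{lem:avoid}
Let $K'$ be a Legendrian link in a contact manifold $Y$ of dimension at least five, and let $U$ be a closed loose chart for one component, disjoint from the others. Let $J\subset Y\setminus K'$ be either a subcritical isotropic link or a Legendrian link which is loose in $Y\setminus K'$. Then $J$ can be moved off $U$ by an isotropic isotopy in $Y\setminus K'$.
\end{lemma}

\begin{proof}
The pair $(U,U\cap K')$ is a standard ball pair. Radial expansion from a point of $U\cap K'$ gives a smooth isotopy preserving $K'$ which pushes $J$ out of $U$. Hence $J$ is formally isotopic in $Y\setminus K'$ to a formal isotropic link in $Y\setminus(K'\cup U)$. The existence $h$-principle realizes the latter by an isotropic link $J'$ in $Y\setminus(K'\cup U)$, which we take to be loose in the Legendrian case. The uniqueness $h$-principle, applied in $Y\setminus K'$, connects $J$ to $J'$. These principles are due to Gromov in the subcritical case and to Murphy in the loose case; see \cite[Chapter 7]{CE} and \cite{Mu}.
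\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:loose}]
Start with the chart from Lemma~\ref{lem:transport}. Apply Lemma~\ref{lem:avoid} to the attaching spheres of $C$ in order of index, recalling that the critical ones are loose in the complement of $K_w$. Isotopies in the complement of $K_w$ do not change the resulting pair up to contactomorphism. So the image of $K_w$ in $S^{2n+1}$ has a loose chart meeting only one component.

Slide the endpoints of the connected sum arcs along the link until they are outside this chart. The arcs are subcritical, so the relative form of the same argument moves them off it. The chart then survives in $\Lambda_w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Appendix~\ref{app:computable}, $\Lambda_w$ can be computed from $w$. If $w\in M$, then $\Lambda_w$ is loose. Its contact homology and characteristic algebra therefore vanish, and its trace is flexible. If $w\notin M$, then Theorem~\ref{thm:nonvanishing} excludes each of these properties, since a flexible domain has trivial wrapped Fukaya category. An algorithm for (1), (2) or (4) would thus decide membership in $M$.

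For (3), stabilize $\Lambda_w$ along a region of Euler characteristic zero. The result is loose and formally isotopic to $\Lambda_w$ \cite{Mu}. By Murphy's $h$-principle, it is Legendrian isotopic to $\Lambda_w$ exactly when $\Lambda_w$ is loose.
\end{proof}

\appendix

\section{The Complexes over $\Z/2$ for $A$ and $B$}\label{app:complexes}

Here we prove Lemma~\ref{lem:local}. By \cite{GKS}, the contact isotopy defining $\Phi$ acts on sheaves, moving their microsupports and preserving simplicity. So it suffices to construct the sheaves for $\widetilde A$ and for $\widetilde P\cup\widetilde B$.

For a $C^1$ function $f$, let $[f]$ be the constant sheaf on $\{t\ge f(q)\}$. It is simple along the $1$-jet graph of $f$, and there is a restriction map $[f]\to[g]$ whenever $f\le g$. Extend each sheet of $\widetilde P$ and $\widetilde B$ to a $C^1$ function on $\R^n$ by letting the two sheets at a cusp continue beyond it as a single coincident graph, keeping its position among the other sheets of the same complex.

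In the following complexes, each arrow is a sum of restriction maps, and generators with no outgoing arrow map to zero.
\begin{itemize}
\item $\{b,r\}$: \quad $b\mapsto r$.
\item $\{a,r\}$: \quad $a\mapsto r$.
\item $\{\ell,r\}$: \quad $\ell_1\mapsto m+r$, \quad $\ell_2\mapsto m$.
\item $\{\ell,a\}$: \quad $\ell_1\mapsto m+a$, \quad $\ell_2\mapsto m$.
\item $\{b,\ell\}$: \quad $b\mapsto\ell_1+\ell_2$, \quad $\ell_1\mapsto m$, \quad $\ell_2\mapsto m$.
\item $\{a,b\}$: \quad $\beta_1\mapsto b+\beta_2$, \quad $b\mapsto a+\beta_3$, \quad $\beta_2\mapsto a+\beta_3$, \quad $a\mapsto\beta_4$, \quad $\beta_3\mapsto\beta_4$.
\end{itemize}
The inequalities required for these maps hold everywhere. Each differential squares to zero modulo $2$, and each complex is exact above all of its sheets. Wherever two sheets coincide, the map between them is an isomorphism, so they contribute no microsupport there. The first five complexes are therefore simple along the indicated components of $\widetilde P$, and the sixth is simple along $a\cup b\cup\widetilde B$. The sixth is the last sheaf required by the lemma.

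It remains to pass from $\widetilde P$ to $\widetilde A$. For $f\le g$, write $[f,g)$ for the complex $[f]\to[g]$, up to shift. Over the slab, the order \eqref{eqn:order} permits the following changes of basis.
\begin{itemize}
\item For $\{\ell,r\}$, replace $m$ by $m+r$ and $\ell_2$ by $\ell_2+\ell_1$. This gives $[\ell_1,m)\oplus[\ell_2,r)$.
\item For $\{\ell,a\}$, replace $a$ by $a+m$. This gives $[\ell_1,a)\oplus[\ell_2,m)$.
\item For $\{b,\ell\}$, replace $\ell_2$ by $\ell_2+\ell_1$. This gives $[b,\ell_2)\oplus[\ell_1,m)$.
\end{itemize}
The other two complexes are already $[b,r)$ and $[a,r)$. In none of the five cases does a summand run from the lower pair to the upper pair. Thus every summand still makes sense after the bump function is subtracted from $\ell_1$ and $a$. Making this replacement over the first small ball gives the required sheaves for $\widetilde A$.\qed

\section{The Computability of $\Lambda_w$}\label{app:computable}

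We give a Legendrian sphere to an algorithm as a program which evaluates a smooth parametrization, and its derivatives, to any requested accuracy. The Legendrian isotopy class is stable under small perturbations, with a tolerance that can be computed from such a program. One may therefore equally well use finite data, such as a sufficiently accurate rational polynomial approximation.

Only finitely many objects in Section~\ref{sec:spheres} are independent of $w$: the local models, the paths of markings for the individual twists, the cobordism $C$, and the contactomorphism from its outer boundary to the standard sphere. These can be approximated by computable objects. The conditions imposed on them are either open, or are restored after approximation by the arguments of Gray and Moser, which only require solving ordinary differential equations. So we may take all of them to be computable. They are built into the algorithm, and no effective form of an $h$-principle is needed.

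Given $w$, the algorithm proceeds as follows.
\begin{itemize}
\item It concatenates the paths of markings, chooses a sufficiently large $R$ and a sufficiently small $u$, and computes $K_w\subset\partial V$ by integrating Liouville and Gray vector fields.
\item It searches through small computable Hamiltonian perturbations for one whose entire image flows to the outer boundary of $C$ and misses the point at infinity. This condition is open and dense. By compactness, it can be confirmed in finite time when it holds.
\item It searches in the same way for disjoint isotropic arcs joining the components, and inserts the standard local model of the connected sum along each of them.
\end{itemize}
Each step terminates, whether or not $w$ lies in $M$.

\end{document}
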